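\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{enumitem}
\setenumerate[1]{label=(\alph*)}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{setting}[theorem]{Setting}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Cone}{Cone}
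\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HH}{H}

\newcommand{\sheafHom}{\mathcal{H}om}
\newcommand{\sheafEnd}{\mathcal{E}nd}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\Dpf}{\mathrm{D}_{\mathrm{pf}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}_{\mathrm{coh}}}
\newcommand{\lotimes}{\otimes^{\mathsf{L}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sira}{\xrightarrow{\sim}}

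\title[Geometricity for semi-orthogonal components]{Geometricity for semi-orthogonal components of algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Orlov asked whether every smooth and proper dg category is an admissible subcategory of the derived category of a smooth projective variety. In characteristic zero, we prove this for all smooth and proper semi-orthogonal components of bounded derived categories of algebraic stacks of finite type. The stack may be singular, non-separated or derived, its stabilizers are arbitrary, and it may carry a coherent sheaf of dg algebras. The result applies to orders of finite global dimension, to noncommutative resolutions and to quasi-BPS categories of K3 surfaces. We deduce it from a factorization theorem: every coherent Fourier--Mukai kernel between two such stacks is a convolution over a smooth projective variety.
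\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:introduction}

A dg category is called \emph{geometric} if it is an admissible subcategory of the derived category of a smooth projective variety. Geometric categories are smooth and proper, and Orlov asked whether the converse holds \cite[Question~4.4]{orlov2016}. The distinction matters in practice. A geometric category inherits a pure Hodge structure and a motive from the ambient variety, and many results on noncommutative varieties take geometricity as a hypothesis.

Semi-orthogonal decompositions are the main source of smooth and proper categories in algebraic geometry. Often, however, the category which is decomposed does not belong to a smooth projective variety. It may belong to a moduli stack with strictly semistable points, or to a sheaf of algebras on a singular variety. Such a category is typically not proper, and it need not have a generator.

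For smooth and proper Deligne--Mumford stacks, geometricity was proved by Bergh, Lunts and Schn\"urer \cite{bls2016}. They connect the stack to a variety by blow-ups and root stacks, and follow the derived category through these modifications. The semi-orthogonal decompositions needed for this were established for arbitrary algebraic stacks by Bergh and Schn\"urer \cite{bs2020}. The strategy rests on destackification, so it requires a smooth stack with finite stabilizers. In this article we remove all such conditions.

We work over a field $k$ of characteristic zero. A \emph{coherent pair} $(X,\cA)$ consists of an algebraic stack $X$ of finite type and a coherent $\cO_X$-algebra $\cA$, not necessarily commutative. We also allow $X$ to be derived and $\cA$ to be a connective dg algebra (see Definition~\ref{d:pair}).

\begin{mtheorem}[{see Theorem~\ref{t:main}}]
\label{t:main-intro}
Let $(X,\cA)$ be a coherent pair. Every smooth and proper semi-orthogonal component of $\Db(X,\cA)$ is geometric. More generally, every smooth and proper retract of $\Db(X,\cA)$ is geometric.
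\end{mtheorem}

The proof does not modify the stack. Instead, we show that smooth projective varieties account for all coherent Fourier--Mukai kernels. We write $*$ for the convolution of kernels (see Definition~\ref{d:convolution}).

\begin{mtheorem}[{see Theorem~\ref{t:factorization}}]
\label{t:factorization-intro}
Let $(Z,\cB)$ and $(X,\cA)$ be coherent pairs, and let $\cM$ be an object of $\Db(Z\times X,\cB\boxtimes\cA)$. Then there are a smooth projective variety $Y$ and objects $\cL\in\Db(Z\times Y,\cB)$ and $\cK\in\Db(Y\times X,\cA)$ such that
\[
\cM\cong\cL*\cK .
\]
\end{mtheorem}

It is essential that $\cM$ is a convolution and not merely a direct summand of one. Indeed, the identity functor of any smooth and proper category is a direct summand of a functor which factors through a smooth projective variety (see Remark~\ref{rem:summands}). A statement up to summands would therefore give no information on Orlov's question.

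The following theorem collects some cases of interest.

\begin{mtheorem}
\label{t:applications-intro}
The following categories are geometric.
\begin{enumerate}[label=(\roman*)]
\item
\label{enum:orders}
The category $\Db(X,\cA)$, where $X$ is a proper scheme or a proper Deligne--Mumford stack and $\cA$ is a coherent $\cO_X$-algebra which locally has finite global dimension. This includes all noncommutative resolutions of proper varieties by sheaves of algebras (Theorem~\ref{t:orders}).
\item
\label{enum:good}
Every smooth category generated by a perfect complex on a stack of finite type with affine diagonal and a proper good moduli space (Theorem~\ref{t:perfect}, Example~\ref{eg:good}).
\item
\label{enum:bps}
The noncommutative hyperk\"ahler varieties of P\u{a}durariu and Toda, that is, the reduced quasi-BPS categories of a K3 surface for a Mukai vector of positive square and a coprime weight (Theorem~\ref{t:bps}).
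\end{enumerate}
\end{mtheorem}

\begin{remark}
\label{rem:references}
Several cases of Theorems~\ref{t:main-intro} and~\ref{t:applications-intro} were known.
\begin{enumerate}
\item
Orlov embeds the perfect complexes over a finite-dimensional algebra into the derived category of a smooth projective variety. Using the categorical resolutions of Kuznetsov and Lunts \cite{kl2015}, he does the same for proper schemes \cite{orlov2016}. Raedschelders and Stevenson treat proper connective dg algebras \cite{rs2022}. These results do not require smoothness, so they are not contained in ours.
\item
Efimov shows that $\Db(X)$, for a separated scheme $X$ of finite type, is a localization of a gluing of smooth projective varieties \cite{efimov2020}. This gives Theorem~\ref{t:main-intro} for left or right admissible subcategories when $X$ is such a scheme and $\cA=\cO_X$.
\item
Part~\ref{enum:orders} with $\cA=\cO_X$ is the characteristic zero theorem of \cite{bls2016}. Our proof of it does not use destackification. For an approach to orders by Azumaya algebras on stacks, see De Deyn \cite{dedeyn2026}.
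\item
Halpern-Leistner and Pomerleano consider certain smooth stacks with stabilizers of positive dimension \cite{hlp2020}. They obtain a motivic form of geometricity, which involves infinitely many Deligne--Mumford stacks.
\end{enumerate}
\end{remark}

\begin{remark}
\label{rem:ideas}
The external inputs of the proof are Orlov's gluing theorem, resolution of singularities and Serre duality. The idea of producing embeddings from a resolution of the diagonal which uses no direct summands is due to Efimov \cite{efimov2023}. He applies it to external products and obtains embeddings into categories with a full exceptional collection. Section~\ref{sec:retracts} supplies the version of this idea that we need, with direct proofs. Noetherian induction through generic Azumaya algebras is used by Elagin, Lunts and Schn\"urer to prove smoothness of derived categories \cite{els2020}, and the passage from Azumaya algebras to Severi--Brauer schemes goes back to Quillen \cite[\S8]{quillen1973}. Our main contribution is Section~\ref{sec:factorization}, where such an induction is carried out on an arbitrary stack, in one variable of a product, and without taking summands.
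\end{remark}

\begin{remark}
We do not settle Orlov's question for arbitrary smooth and proper dg categories. Theorem~\ref{t:main-intro} says that no counterexample can be obtained by decomposing a category of the form $\Db(X,\cA)$. We do not know whether the theorem holds for smooth and proper full subcategories which are not retracts.
\end{remark}

\subsection{Outline}
Section~\ref{sec:preliminaries} fixes the conventions for dg categories and coherent pairs. Section~\ref{sec:retracts} is purely categorical and draws two consequences from the gluing theorem. In Section~\ref{sec:factorization}, we prove Theorem~\ref{t:factorization-intro}. Theorems~\ref{t:main-intro} and~\ref{t:applications-intro} are deduced from it in Section~\ref{sec:applications}.


\section{Preliminaries}
\label{sec:preliminaries}

Throughout, $k$ is a field of characteristic zero, and unadorned products and tensor products are taken over $k$. Varieties need not be connected. Stacks of finite type are understood to be quasi-compact and quasi-separated. A complex of vector spaces is called \emph{finite} if its total cohomology has finite dimension.

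\subsection{Dg categories}
By a \emph{dg category}, we mean a small $k$-linear dg category which is pretriangulated and idempotent complete, and by a \emph{functor} we mean a quasi-functor. Equivalently, the reader may work with small idempotent complete stable $k$-linear $\infty$-categories. Functors form a dg category $\Fun(\sS,\sT)$, so we can take cones and homotopy fiber products of natural transformations.

The tensor product $\sS\otimes\sT$ is the category of perfect modules over the naive tensor product. It is classically generated by the objects $s\otimes t$, and
\[
\RHom(s\otimes t,s'\otimes t')=\RHom(s,s')\otimes\RHom(t,t').
\]
We write $\Ind\sT$ for the derived category of all $\sT$-modules. Its subcategory of compact objects is $\sT$. A functor $F\colon\sB\to\sT$ extends to modules, and the extension has a right adjoint $F^r\colon\Ind\sT\to\Ind\sB$ which preserves colimits. For any $\sS$, the functor $\id_\sS\otimes F^r$ is right adjoint to $\id_\sS\otimes F$.

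A dg category is \emph{smooth and proper} if it has a classical generator, its morphism complexes are finite, and its diagonal bimodule is perfect. We use two standard properties of such a category $\sC$ (see \cite{toen2007} and \cite[Section~2.2]{tv2007}).
\begin{enumerate}[label=\textbf{D\arabic*},ref=D\arabic*]
\item
\label{enum:kernels}
Sending $c\otimes t$ to $\RHom(c,-)\otimes t$ defines equivalences
\[
\sC^\op\otimes\sT\sira\Fun(\sC,\sT),\qquad
\Ind(\sC^\op\otimes\sT)\sira\Fun(\sC,\Ind\sT),
\]
which are natural in $\sT$.
\item
\label{enum:adjoints}
A $\sC$-module with finite values is perfect. Hence a functor $F\colon\sC\to\sT$ has a right adjoint $\sT\to\sC$ as soon as all complexes $\RHom(Fc,t)$ are finite.
\end{enumerate}

\begin{definition}
\label{d:retract}
A dg category $\sC$ is a \emph{retract} of $\sT$ if there are functors $F\colon\sC\to\sT$ and $G\colon\sT\to\sC$ with $GF\cong\id_\sC$.
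\end{definition}

The functor $F$ is not required to be fully faithful.

\begin{example}
\label{eg:components}
Let $\sT=\langle\sT_i\mid i\in I\rangle$ be a semi-orthogonal decomposition indexed by a totally ordered set, which may be infinite. The subcategory $\sT_{\geq i}$ is right admissible in $\sT$, and $\sT_i$ is left admissible in $\sT_{\geq i}$. The composite of the two adjoints exhibits $\sT_i$ as a retract of $\sT$.
\end{example}

\subsection{Geometric categories and gluing}

\begin{definition}[{\cite[Section~4]{orlov2016}}]
A dg category is \emph{geometric} if it is equivalent to an admissible subcategory of $\Dpf(Y)$ for a smooth projective variety $Y$.
\end{definition}

By Orlov's blow-up formula, we may always replace $Y$ by the blow-up of a projective space along $Y$. In particular, $Y$ can be chosen connected. A smooth and proper full subcategory of a geometric category is admissible, and hence geometric.

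Let $N\colon\sB_2\to\sB_1$ be a functor. The \emph{gluing} $\Gl(N)$ is the dg category of triples $b=(b_1,b_2,\mu)$, where $b_i\in\sB_i$ and $\mu\colon b_1\to Nb_2$ is a morphism (cf.\ \cite[Section~4]{kl2015}). The complex $\RHom(b,b')$ is the homotopy fiber of the map
\begin{equation}
\label{eq:gluing-hom}
\begin{aligned}
\RHom(b_1,b_1')\oplus\RHom(b_2,b_2')&\to\RHom(b_1,Nb_2'),\\
(f_1,f_2)&\mapsto\mu'\circ f_1-N(f_2)\circ\mu.
\end{aligned}
\end{equation}
Functors $F_i\colon\sC\to\sB_i$ together with a natural transformation $F_1\to NF_2$ define a functor $\sC\to\Gl(N)$. The category $\Gl(N)$ has a semi-orthogonal decomposition with components $\sB_1$ and $\sB_2$.

\begin{theorem}[{Orlov, \cite[Theorem~4.15]{orlov2016}}]
\label{t:gluing}
If $\sB_1$ and $\sB_2$ are geometric, then $\Gl(N)$ is geometric for every functor $N\colon\sB_2\to\sB_1$.
\end{theorem}

For any dg category $\sS$, the natural functor
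\begin{equation}
\label{eq:gluing-tensor}
\sS\otimes\Gl(N)\to\Gl(\id_\sS\otimes N)
\end{equation}
is an equivalence. It is fully faithful by \eqref{eq:gluing-hom}, and its image contains both components.

\subsection{Derived categories of coherent pairs}

\begin{definition}
\label{d:pair}
A \emph{coherent pair} $(X,\cA)$ consists of
\begin{enumerate}
\item
a derived algebraic stack $X$ whose truncation is an algebraic stack of finite type over $k$, and for which all sheaves $\cH^i(\cO_X)$ are coherent;
\item
an associative algebra $\cA$ in $\Dqc(X)$ such that $\cH^i(\cA)$ is coherent for all $i$ and vanishes for $i>0$.
\end{enumerate}
The pair is \emph{classical} if $X$ is an ordinary stack and $\cA$ is concentrated in degree zero. We write $\Db(X,\cA)$ for the dg category of right $\cA$-modules in $\Dqc(X)$ with bounded coherent cohomology.
\end{definition}

A reader who only cares about classical pairs may assume throughout that all pairs are classical. We omit $\cA$ from the notation if $\cA=\cO_X$, and we keep the symbol $\cA$ for its pull-back along a projection. Functors between derived categories carry no derived decorations.

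The standard t-structure on $\Db(X,\cA)$ is bounded. Its heart is the noetherian abelian category of coherent $\cH^0(\cA)$-modules on the truncation of $X$. On a classical pair, every quasi-coherent module is the union of its coherent submodules (see \cite[Proposition~15.4]{lmb2000} and \cite[Cohomology of Algebraic Stacks]{stacks-project}). In particular, coherent modules extend from open substacks.

\begin{lemma}
\label{l:duality}
For a coherent pair $(X,\cA)$, there is an equivalence
\[
\Db(X,\cA)^\op\cong\Db(X,\cA^\op).
\]
\end{lemma}
\begin{proof}
Let $\omega_X$ be the dualizing complex of $X$. It is a bounded below object of $\Dqc(X)$. On a smooth affine chart, it restricts to the dualizing complex of the chart, up to a shifted line bundle. The functor $\mathbb{D}=\sheafHom(-,\omega_X)$ preserves $\Db(X)$, and the biduality map $\id\to\mathbb{D}\mathbb{D}$ is an isomorphism on this category (see \cite[Sections~9 and~11]{gaitsgory2013} and \cite[Section~4.4]{dg2013}). The functor $\mathbb{D}$ exchanges right and left $\cA$-modules, and the biduality map is $\cA$-linear. Since a map of modules is invertible if its underlying map of complexes is, the lemma follows.
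\end{proof}

\begin{lemma}
\label{l:kunneth}
Let $(Z,\cB)$ and $(X,\cA)$ be coherent pairs. Then the external product
\begin{equation}
\label{eq:kunneth}
\boxtimes\colon\Db(Z,\cB)\otimes\Db(X,\cA)\to\Db(Z\times X,\cB\boxtimes\cA)
\end{equation}
is fully faithful. It is an equivalence if $(X,\cA)=(Y,\cO_Y)$ for a smooth projective variety $Y$.
\end{lemma}
\begin{proof}
For the first claim, we must show that the natural map
\[
\RHom(\cL,\cL')\otimes\RHom(\cK,\cK')\to\RHom(\cL\boxtimes\cK,\cL'\boxtimes\cK')
\]
is a quasi-isomorphism. Suppose first that $Z$ and $X$ are affine. The claim is clear if $\cL$ and $\cK$ are perfect modules. In general, they receive maps from perfect modules whose cones lie in arbitrarily negative degrees. As $\cL'$ and $\cK'$ are bounded, this replacement does not change either side in a given degree.

In general, choose smooth hypercovers of $Z$ and $X$ by affine derived schemes. The morphism complexes are totalizations of the corresponding complexes on the hypercovers, and these are uniformly bounded below. Only finitely many cosimplicial degrees contribute to a given cohomology group. Hence totalization commutes with the tensor products over $k$, and the claim follows from the affine case.

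Let $Y$ be smooth and projective. The structure sheaf of the diagonal of $Y$ lies in the thick subcategory generated by external products $E\boxtimes E'$ of perfect complexes. Thus any $\cM\in\Db(Z\times Y,\cB)$ lies in the thick subcategory generated by the objects $\pr_{Z*}(\cM\otimes\pr_Y^*E)\boxtimes E'$. The essential image of \eqref{eq:kunneth} is thick, so it contains $\cM$.
\end{proof}

\begin{definition}
\label{d:convolution}
Let $Y$ be a smooth projective variety. The \emph{convolution} of $\cL\in\Db(Z\times Y,\cB)$ and $\cK\in\Db(Y\times X,\cA)$ is the object
\[
\cL*\cK:=p_*\delta^*(\cL\boxtimes\cK)\in\Db(Z\times X,\cB\boxtimes\cA),
\]
where $\delta\colon Z\times Y\times X\to Z\times Y\times Y\times X$ is induced by the diagonal and $p$ is the projection to $Z\times X$.
\end{definition}

The convolution has bounded coherent cohomology because $\delta$ has finite tor-dimension and $p$ is projective. Taking $Z=\Spec k$ gives the Fourier--Mukai transform
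\[
\Phi_\cK\colon\Dpf(Y)\to\Db(X,\cA),\qquad E\mapsto E*\cK.
\]
By \ref{enum:kernels} and Lemma~\ref{l:kunneth}, every functor $\Dpf(Y)\to\Db(X,\cA)$ is of this form. Base change and the projection formula give a natural isomorphism $(\cL_0\boxtimes E)*\cK\cong\cL_0\boxtimes\Phi_\cK(E)$. If we view $\cL$ as an object of $\Db(Z,\cB)\otimes\Dpf(Y)$ and \eqref{eq:kunneth} as an inclusion, we therefore have
\begin{equation}
\label{eq:convolution}
\cL*\cK\cong(\id\otimes\Phi_\cK)(\cL).
\end{equation}


\section{Retracts and factorizable objects}
\label{sec:retracts}

In this section, we apply Theorem~\ref{t:gluing} twice. First we choose a gluing functor which turns a retraction into a fully faithful embedding. Then we choose one which realizes a given cone.

\subsection{Retracts of geometric categories}

\begin{lemma}
\label{l:retract-saturated}
A retract of a smooth and proper dg category is smooth and proper.
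\end{lemma}
\begin{proof}
Let $F\colon\sC\to\sB$ and $G\colon\sB\to\sC$ satisfy $GF\cong\id$, with $\sB$ smooth and proper. The morphism complexes of $\sC$ are direct summands of morphism complexes of $\sB$. The functor $G$ is essentially surjective, so it takes a classical generator to a classical generator. Finally, $F$ and $G$ induce maps of bimodules
\[
\Delta_\sC\cong(G^\op\otimes G)(F^\op\otimes F)\Delta_\sC\to(G^\op\otimes G)\Delta_\sB\to\Delta_\sC,
\]
where $\Delta$ denotes the diagonal bimodule. Their composite is invertible, so $\Delta_\sC$ is a direct summand of a perfect bimodule.
\end{proof}

\begin{proposition}
\label{p:retract}
A retract of a geometric dg category is geometric.
\end{proposition}
\begin{proof}
Let $\sB$ be geometric, and let $F\colon\sC\to\sB$ and $G\colon\sB\to\sC$ be functors with $GF\cong\id$. We fix such an isomorphism and suppress it from the notation. By Lemma~\ref{l:retract-saturated} and \ref{enum:adjoints}, there are right adjoints $F^r\colon\sB\to\sC$ and $G^r\colon\sC\to\sB$.

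Let $\alpha\colon F\to G^r$ be adjoint to the identification $GF=\id$. Let $\beta\colon F^r=GFF^r\to G$ be induced by the counit. We obtain a diagram
\[
N_1:=FG\xrightarrow{\ \alpha G\ }N_0:=G^rG\xleftarrow{\ G^r\beta\ }N_2:=G^rF^r
\]
of endofunctors of $\sB$. Let $N$ be its homotopy fiber product.

Let $\mu_1\colon F\to N_1F$ be the identification $F=FGF$. Let $\mu_2\colon F\to N_2F$ be adjoint to the unit $GF=\id\to F^rF$. The two resulting maps $F\to N_0F$ are both adjoint to the identity of $GF$. For $\mu_1$, this is the definition of $\alpha$, and for $\mu_2$ it is a triangle identity. Hence $\mu_1$ and $\mu_2$ lift to a natural transformation $\mu\colon F\to NF$, and we get a functor
\[
E\colon\sC\to\Gl(N),\qquad c\mapsto(Fc,Fc,\mu_c).
\]
By Theorem~\ref{t:gluing}, it suffices to show that $E$ is fully faithful.

Fix objects $c,c'\in\sC$, and consider the graded vector spaces
\[
H=\Ext^*(c,c'),\qquad T=\Ext^*(Fc,Fc'),\qquad T_i=\Ext^*(Fc,N_iFc').
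\]
The functors $F$ and $G$ induce maps $u\colon H\to T$ and $r\colon T\to H$ with $ru=\id$. The adjunctions give identifications
\[
T_1=T,\qquad T_0=\Ext^*(GFc,GFc')=H,\qquad T_2=\Ext^*(GFc,F^rFc')=T.
\]
Under these, both maps $T_1\to T_0$ and $T_2\to T_0$ become $r$. Moreover, for $f\in T$ we have
\[
\mu_1\circ f=f,\quad N_1(f)\circ\mu_1=urf,\quad
\mu_2\circ f=urf,\quad N_2(f)\circ\mu_2=f.
\]
Since $r$ is surjective, the long exact sequence of the fiber product shows that
\[
\Ext^*(Fc,NFc')=\{(t_1,t_2)\in T\oplus T\mid rt_1=rt_2\}.
\]
On cohomology, the map \eqref{eq:gluing-hom} for the objects $Ec$ and $Ec'$ is thus
\[
(f_1,f_2)\mapsto(f_1-urf_2,\ urf_1-f_2).
\]
It is surjective, because $(t_1,t_2)$ is the image of $(t_1,urt_1-t_2)$. Its kernel consists of the pairs $(uh,uh)$ with $h\in H$. So $\Ext^*(Ec,Ec')$ is identified with the space of these pairs. The functor $E$ sends $h$ to $(uh,uh)$, which completes the proof.
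\end{proof}

\subsection{Factorizable objects}

\begin{definition}
\label{d:factorizable}
Let $\sS$ and $\sT$ be dg categories. An object of $\sS\otimes\sT$ is \emph{factorizable} if it is isomorphic to $(\id\otimes P)(q)$ for a geometric category $\sB$, a functor $P\colon\sB\to\sT$ and an object $q\in\sS\otimes\sB$.
\end{definition}

A geometric category is a retract of some $\Dpf(Y)$ with $Y$ smooth and projective. We may therefore always take $\sB=\Dpf(Y)$ in this definition.

\begin{proposition}
\label{p:cones}
The factorizable objects form a strictly full triangulated subcategory of $\sS\otimes\sT$.
\end{proposition}
\begin{proof}
Only closure under cones requires an argument. For $i=1,2$, let $\sB_i$, $P_i$ and $q_i$ be as in Definition~\ref{d:factorizable}, and let
\[
\phi\colon(\id\otimes P_1)(q_1)\to(\id\otimes P_2)(q_2)
\]
be a morphism. By adjunction, $\phi$ corresponds to a morphism
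\[
\phi^\sharp\colon q_1\to(\id\otimes P_1^rP_2)(q_2)
\]
in $\Ind(\sS\otimes\sB_1)$. By \ref{enum:kernels}, the functor $P_1^rP_2\colon\sB_2\to\Ind\sB_1$ is a filtered colimit of functors $N_\lambda\colon\sB_2\to\sB_1$. The target of $\phi^\sharp$ is then the colimit of the objects $(\id\otimes N_\lambda)(q_2)$. Since $q_1$ is compact, $\phi^\sharp$ factors through a morphism
\[
\psi\colon q_1\to(\id\otimes N)(q_2),
\]
where $N$ is one of the $N_\lambda$. Let $\nu\colon P_1N\to P_2$ be adjoint to the map $N\to P_1^rP_2$. By construction,
\begin{equation}
\label{eq:phi}
\phi=(\id\otimes\nu)_{q_2}\circ(\id\otimes P_1)(\psi)
\end{equation}
in the homotopy category.

The category $\Gl(N)$ is geometric by Theorem~\ref{t:gluing}. Define $P\colon\Gl(N)\to\sT$ by
\[
P(b_1,b_2,\mu)=\Cone\bigl(P_1b_1\xrightarrow{P_1\mu}P_1Nb_2\xrightarrow{\nu}P_2b_2\bigr).
\]
By \eqref{eq:gluing-tensor}, the triple $(q_1,q_2,\psi)$ defines an object $q\in\sS\otimes\Gl(N)$. Equation \eqref{eq:phi} shows that $(\id\otimes P)(q)\cong\Cone(\phi)$.
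\end{proof}

\begin{remark}
\label{rem:summands}
The objects $s\otimes t$ are factorizable, with $\sB=\Dpf(\Spec k)$. By Proposition~\ref{p:cones}, every object of $\sS\otimes\sT$ is therefore a direct summand of a factorizable one. This is why direct summands have to be avoided in the next section.
\end{remark}


\section{Factorization of Fourier--Mukai kernels}
\label{sec:factorization}

We now show that every kernel is built from convolutions by shifts and cones. The argument is a noetherian induction on the second factor. At the generic point of that factor, a kernel contains a piece which is governed by a division algebra, and the variety $Y$ will be a compactified Severi--Brauer scheme for this algebra.

In Sections~\ref{sec:simple} and~\ref{sec:generic}, tensor products and push-forwards of sheaves are underived unless we indicate otherwise.

\subsection{Generically simple modules}
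\label{sec:simple}

\begin{setting}
\label{set:generic}
Let $(Z,\cB)$ and $(X,\cA)$ be classical coherent pairs, with $X$ integral. Fix a smooth surjection $\Spec R\to Z$ of finite type. Fix a smooth morphism of finite type from an integral affine scheme $X_0$ to $X$, and let $\eta\colon\Spec L\to X$ be its restriction to the generic point of $X_0$. The letter $U$ always denotes a dense open substack of $X$. A module or a complex on $Z\times X$ is called \emph{negligible} if it vanishes on $Z\times U$ for some $U$.
\end{setting}

The \emph{rank} of a coherent sheaf $\cS$ on $U$ is the dimension of $\eta^*\cS$ over $L$.

\begin{remark}
\label{rem:spreading}
A coherent sheaf on $Z\times U$ whose pull-back to $\Spec R\times\Spec L$ vanishes becomes zero after shrinking $U$. To see this, shrink $X_0$ so that it maps to $U$. The pull-back of the sheaf to $\Spec R\times X_0$ is a finitely generated module, so it is killed by a single non-zero function $f$ on $X_0$. We can replace $U$ by the image of the locus $f\neq0$.
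\end{remark}

\begin{lemma}
\label{l:simple}
In Setting~\ref{set:generic}, let $\mathcal{F}$ be a non-zero quasi-coherent $\cA$-module in which every non-zero coherent submodule has positive rank. Let $\cS\subset\mathcal{F}$ be a non-zero coherent submodule of minimal rank, and put
\[
D=\varinjlim_U\End_\cA(\cS|_U),\qquad H=\varinjlim_U\Hom_\cA(\cS|_U,\mathcal{F}|_U).
\]
\begin{enumerate}
\item
\label{enum:division}
The ring $D$ is a division algebra of finite dimension over its center $K$, and $K$ is a finitely generated field extension of $k$.
\item
\label{enum:injective}
The evaluation map $H\otimes_D\eta^*\cS\to\eta^*\mathcal{F}$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the abelian category of coherent $\cA$-modules modulo those of rank zero. It is the colimit of the categories of coherent $\cA|_U$-modules. By minimality of the rank, $\cS$ is a simple object of this category. Its endomorphism ring $D$ is therefore a division ring.

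\ref{enum:division}
The homomorphism $D\to\End_L(\eta^*\cS)$ is injective, so $D$ satisfies a polynomial identity. By Kaplansky's theorem \cite{kaplansky1948}, it has finite dimension over $K$. The $L$-subalgebra of $\End_L(\eta^*\cS)$ generated by $K$ is commutative and finite over $L$. The field $K$ embeds into any of its residue fields. These are finitely generated over $k$, and hence so is $K$.

\ref{enum:injective}
Let $f_1,\dots,f_n\in H$ be linearly independent over $D$. They define a map $\cS|_U^{\oplus n}\to\mathcal{F}|_U$ for some $U$. Suppose that its kernel has positive rank. In the quotient category, the kernel is then a non-zero subobject of $\cS^{\oplus n}$, so it contains a copy of $\cS$. This copy gives elements $d_1,\dots,d_n\in D$, not all zero, with $\sum f_id_i=0$. This is a contradiction. So the kernel has rank zero, and the claim follows since $\eta$ is flat.
\end{proof}

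\subsection{Convolutions at the generic point}
\label{sec:generic}

\begin{lemma}
\label{l:azumaya}
In Setting~\ref{set:generic}, let $V=\Spec C$ be a smooth affine variety and $\Lambda$ an Azumaya algebra over $C$. Let $\cS$ be a coherent $\cA$-module on $U$ together with a homomorphism of $k$-algebras $\Lambda\to\End_\cA(\cS)$. Let $\cN$ be a quasi-coherent right $\cB\otimes\Lambda$-module on $Z$ which is locally finitely generated. Then there are a smooth projective variety $Y$, a coherent $\cB$-module $\cL$ on $Z\times Y$ and a coherent $\cA$-module $\cK$ on $Y\times X$ such that
\[
(\cL*\cK)|_{Z\times U}\cong\pr_Z^*\cN\lotimes_\Lambda\pr_U^*\cS.
\]
\end{lemma}
\begin{proof}
Using the actions of $C$, we regard $\cN$ as a coherent sheaf $\widetilde\cN$ on $Z\times V$, and $\cS$ as a coherent sheaf $\widetilde\cS$ on $V\times U$. The support of $\widetilde\cS$ is finite over $U$, since $C\otimes\cO_U$ acts on $\cS$ through a subalgebra of the coherent algebra $\sheafEnd_{\cO_U}(\cS)$.

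Let $\pi\colon P\to V$ be the Severi--Brauer scheme of $\Lambda$. We write $\pi$ for its base changes as well. There is a vector bundle $\cJ$ on $P$ with
\begin{equation}
\label{eq:splitting}
\pi^*\Lambda\cong\sheafEnd(\cJ)=\cJ\otimes\cJ^\vee.
\end{equation}
The variety $P$ is smooth and quasi-projective. By Hironaka's theorem \cite{hironaka1964}, it is an open subvariety of a smooth projective variety $Y$. Consider the coherent modules
\[
\cL_0=\pi^*\widetilde\cN\otimes_{\pi^*\Lambda}\cJ\quad\text{on }Z\times P,\qquad
\cK_0=\cJ^\vee\otimes_{\pi^*\Lambda}\pi^*\widetilde\cS\quad\text{on }P\times U.
\]
Let $\cL$ be any coherent $\cB$-module on $Z\times Y$ which extends $\cL_0$. The support of $\cK_0$ is proper over $U$, so it is closed in $Y\times U$. Thus $\cK_0$ extends by zero to a coherent $\cA$-module on $Y\times U$. Let $\cK$ be any coherent extension of this module to $Y\times X$.

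Over $Z\times U$, the complex $\delta^*(\cL\boxtimes\cK)$ is supported in $Z\times P\times U$. The bundles $\cJ$ and $\cJ^\vee$ are locally projective over $\pi^*\Lambda$. By \eqref{eq:splitting}, the restriction of the complex to $Z\times P\times U$ is therefore
\[
\cL_0\lotimes_{\cO_P}\cK_0\cong\pi^*\bigl(\widetilde\cN\lotimes_\Lambda\widetilde\cS\bigr),
\]
where we omit pull-backs along projections. We have $\mathsf{R}\pi_*\pi^*\cong\id$, because $\pi$ is \'etale locally a projective space. Pushing forward along $\pi$, and then along the affine morphism $Z\times V\times U\to Z\times U$, gives the result.
\end{proof}

\begin{proposition}
\label{p:generic}
In Setting~\ref{set:generic}, let $\cM$ be a non-zero coherent $\cB\boxtimes\cA$-module without non-zero negligible submodules. Then there are a non-zero coherent submodule $\cM'\subset\cM$ and a convolution $\cL*\cK$ which are isomorphic on $Z\times U$ for some $U$.
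\end{proposition}
\begin{proof}
The hypothesis means that $\cM\to j_*j^*\cM$ is injective for every open immersion $j\colon Z\times U\to Z\times X$. Let $\mathcal{F}$ be the push-forward to $X$ of the pull-back of $\cM$ to $\Spec R\times X$. It is a non-zero quasi-coherent $\cA$-module. By flat base change, it has no non-zero submodule which vanishes on some $U$. So Lemma~\ref{l:simple} applies, and we use its notation $\cS$, $D$, $H$ and $K$. The transition maps in the colimits defining $D$ and $H$ are injective.

For each $U$, consider the quasi-coherent $\cB$-module
\[
\cH_U=\pr_{Z*}\sheafHom_\cA\bigl(\pr_U^*(\cS|_U),\cM|_{Z\times U}\bigr)
\]
on $Z$. It carries a right action of $\End_\cA(\cS|_U)$, and its module of sections over $\Spec R$ is $\Hom_\cA(\cS|_U,\mathcal{F}|_U)$. In particular, $\cH_X$ is non-zero and embeds into each $\cH_U$. Choose a non-zero coherent submodule $\cN_0\subset\cH_X$.

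By Lemma~\ref{l:simple}\ref{enum:division}, we can spread out $D$. That is, there are a smooth finitely generated $k$-subalgebra $C\subset K$ with fraction field $K$, and an Azumaya $C$-algebra $\Lambda\subset D$ with $\Lambda\otimes_CK=D$. As $\Lambda$ is a finitely generated $k$-algebra, it is contained in $\End_\cA(\cS|_U)$ for some $U$. Put
\[
\cN=\cN_0\cdot\Lambda\subset\cH_U.
\]
Lemma~\ref{l:azumaya} applies to $\cN$ and $\cS|_U$. It gives a convolution $\cL*\cK$, and evaluation defines a morphism
\[
e\colon(\cL*\cK)|_{Z\times U}\cong\pr_Z^*\cN\lotimes_\Lambda\pr_U^*(\cS|_U)\to\cM|_{Z\times U}.
\]

We compute the pull-back of $e$ along the flat morphism from $\Spec R\times\Spec L$. Let $N\subset H$ be the module of sections of $\cN$ over $\Spec R$. The $\Lambda$-module $\eta^*\cS$ is flat, because it is a module over the division ring $D$, which is a central localization of $\Lambda$. So the pull-back of $e$ is the map of modules
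\[
N\otimes_\Lambda\eta^*\cS=(N\otimes_CK)\otimes_D\eta^*\cS\to H\otimes_D\eta^*\cS\to\eta^*\mathcal{F}.
\]
The first arrow is injective, since $N$ is a $C$-submodule of the $K$-vector space $H$. The second is injective by Lemma~\ref{l:simple}\ref{enum:injective}. The source is non-zero, since $N\neq0$.

The cohomology sheaves of $\cL*\cK$ are coherent and finite in number. By Remark~\ref{rem:spreading}, we can shrink $U$ so that the source of $e$ is a sheaf in degree zero and $e$ is injective. The preimage $\cM'\subset\cM$ of the submodule $j_*(\operatorname{im}e)\subset j_*j^*\cM$ has the required properties.
\end{proof}

\subsection{The factorization theorem}

\begin{proposition}
\label{p:devissage}
Let $(Z,\cB)$ and $(X,\cA)$ be coherent pairs. Let $\sG$ be the smallest strictly full triangulated subcategory of $\Db(Z\times X,\cB\boxtimes\cA)$ which contains all convolutions over smooth projective varieties. Then $\sG$ is the whole category.
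\end{proposition}
\begin{proof}
It is enough to show that $\sG$ contains the heart of the standard t-structure. Convolution commutes with push-forward along closed immersions into $Z$ or $X$, and with restriction of scalars. Every object of the heart is obtained by these operations from the truncations of $Z$ and $X$, equipped with the algebras $\cH^0(\cB)$ and $\cH^0(\cA)$. We may thus assume that both pairs are classical.

The claim is trivial if $X$ is empty. By noetherian induction, we may assume that it holds for the restriction of $\cA$ to every closed substack of $X$ other than $X$ itself. Then $\sG$ contains every coherent module which is killed by a non-zero coherent ideal of $\cO_X$. If $X$ is not integral, there are non-zero coherent ideals $I_1,I_2\subset\cO_X$ with $I_1I_2=0$. Any coherent module $\cM$ is an extension of $\cM/I_1\cM$ by $I_1\cM$, so it lies in $\sG$.

Assume now that $X$ is integral, so that we are in Setting~\ref{set:generic}. A negligible coherent module is killed by a power of a non-zero ideal of $\cO_X$. Hence all negligible complexes lie in $\sG$.

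Next, let $\cM_1$ and $\cM_2$ be coherent modules which are isomorphic on some open substack $j\colon Z\times U\to Z\times X$. Let $\cM_3$ be the sum of their images in $j_*j^*\cM_1$. The maps $\cM_i\to\cM_3$ have negligible kernels and cokernels. So $\cM_1$ lies in $\sG$ if and only if $\cM_2$ does. It follows that a coherent module lies in $\sG$ whenever it is isomorphic to a convolution on some $Z\times U$. Indeed, the cohomology sheaves of such a convolution in non-zero degrees are negligible, so its cohomology sheaf in degree zero lies in $\sG$.

Together with Proposition~\ref{p:generic}, this shows that every non-zero coherent module has a non-zero submodule in $\sG$. Now let $\cM$ be any coherent module. Since $\cM$ is noetherian, it has a submodule $\cM'$ which is maximal among those lying in $\sG$. As $\sG$ is closed under extensions, the quotient $\cM/\cM'$ has no non-zero submodule in $\sG$. Hence $\cM=\cM'$.
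\end{proof}

\begin{theorem}[Factorization]
\label{t:factorization}
Let $(Z,\cB)$ and $(X,\cA)$ be coherent pairs. Then the external product
\[
\Db(Z,\cB)\otimes\Db(X,\cA)\to\Db(Z\times X,\cB\boxtimes\cA)
\]
is an equivalence, and every object of its source is factorizable. Equivalently, every object of its target is isomorphic to a convolution $\cL*\cK$ over a smooth projective variety.
\end{theorem}
\begin{proof}
The functor is fully faithful by Lemma~\ref{l:kunneth}. By \eqref{eq:convolution}, the images of the factorizable objects are precisely the convolutions, up to isomorphism. Proposition~\ref{p:cones} shows that they form a triangulated subcategory. By Proposition~\ref{p:devissage}, this subcategory is the whole target.
\end{proof}

\begin{remark}
For stacks with affine stabilizers and without sheaves of algebras, the first assertion of Theorem~\ref{t:factorization} is the K\"unneth formula of Drinfeld and Gaitsgory \cite[Section~4.2]{dg2013}.
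\end{remark}


\section{Applications}
\label{sec:applications}

We begin with the general geometricity theorem and then specialize it.

\begin{theorem}[Geometricity]
\label{t:main}
Let $(X,\cA)$ be a coherent pair, and let $\sC$ be a smooth and proper dg category which is a retract of $\Db(X,\cA)$. Then $\sC$ is geometric. In particular, every smooth and proper component of a finite or infinite semi-orthogonal decomposition of $\Db(X,\cA)$ is geometric.
\end{theorem}
\begin{proof}
Put $\sT=\Db(X,\cA)$ and $\sT'=\Db(X,\cA^\op)$. By Lemma~\ref{l:duality}, the category $\sC^\op$ is a retract of $\sT'$. Choose functors
\[
\sC\xrightarrow{F}\sT\xrightarrow{G}\sC,\qquad
\sC^\op\xrightarrow{F'}\sT'\xrightarrow{G'}\sC^\op
\]
whose composites are isomorphic to the identities. Let $\Delta\in\sC^\op\otimes\sC$ be the object which corresponds to $\id_\sC$ under \ref{enum:kernels}.

By Theorem~\ref{t:factorization}, there are a smooth projective variety $Y$, a functor $\Phi\colon\Dpf(Y)\to\sT$ and an object $q\in\sT'\otimes\Dpf(Y)$ such that
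\[
(F'\otimes F)(\Delta)\cong(\id\otimes\Phi)(q).
\]
Applying $G'\otimes G$ gives
\[
\Delta\cong(\id\otimes G\Phi)(q'),\qquad\text{where }q'=(G'\otimes\id)(q)\in\sC^\op\otimes\Dpf(Y).
\]
Under \ref{enum:kernels}, the object $q'$ corresponds to a functor $\Psi\colon\sC\to\Dpf(Y)$, and the last isomorphism reads $\id_\sC\cong G\Phi\Psi$. Hence $\sC$ is a retract of $\Dpf(Y)$, and it is geometric by Proposition~\ref{p:retract}. The final assertion follows from Example~\ref{eg:components}.
\end{proof}

\begin{corollary}
\label{c:invariants}
Let $\sC$ be as in Theorem~\ref{t:main}. There is a smooth projective variety $Y$ such that the value of any additive invariant on $\sC$ is a direct summand of its value on $Y$. In particular, $\mathrm{K}_i(\sC)=0$ for $i<0$. If $k=\mathbb{C}$, then the topological K-groups of $\sC$ are finitely generated and carry pure Hodge structures, and the Chern character induces an isomorphism $\mathrm{K}^{\mathrm{top}}_*(\sC)\otimes_{\mathbb{Z}}\mathbb{C}\cong\mathrm{HP}_*(\sC)$.
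\end{corollary}
\begin{proof}
These statements hold for admissible subcategories of $\Dpf(Y)$. For those on topological K-theory, see \cite{blanc2016} and \cite[Section~5]{perry2022}.
\end{proof}

\subsection{Orders and noncommutative resolutions}
In the next theorem, smoothness of the category is part of the conclusion.

\begin{theorem}
\label{t:orders}
Let $X$ be a proper Deligne--Mumford stack, for instance a proper scheme. Let $\cA$ be a coherent $\cO_X$-algebra such that every coherent right $\cA$-module has finite projective dimension \'etale locally. Then $\Db(X,\cA)$ is geometric.
\end{theorem}
\begin{proof}
Put $\sT=\Db(X,\cA)$ and $\sT'=\Db(X,\cA^\op)$. Every object of $\sT$ is locally perfect over $\cA$, and coherent sheaves on $X$ have finite cohomology. Hence there is a functor
\[
\mathrm{ev}\colon\sT\otimes\sT'\to\Dpf(\Spec k),\qquad
\mathcal{E}\otimes\mathcal{E}'\mapsto\mathsf{R}\Gamma(X,\mathcal{E}\otimes_\cA\mathcal{E}').
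\]
By Theorem~\ref{t:factorization}, we may identify $\sT'\otimes\sT$ with $\Db(X\times X,\cA^\op\boxtimes\cA)$. For $\mathcal{E}\in\sT$ and $\cM\in\sT'\otimes\sT$, there is a natural isomorphism
\[
(\mathrm{ev}\otimes\id)(\mathcal{E}\otimes\cM)\cong\pr_{2*}(\pr_1^*\mathcal{E}\otimes_\cA\cM).
\]
It suffices to construct it naturally on external products, where it is given by base change and the projection formula.

The diagonal of $X$ is finite. So the push-forward of the bimodule $\cA$ along the diagonal is a coherent module, and we take it as $\cM$. The right hand side is then naturally isomorphic to $\mathcal{E}$. By Theorem~\ref{t:factorization}, we can write $\cM\cong(\id\otimes\Phi)(q)$ with $\Phi\colon\Dpf(Y)\to\sT$ and $q\in\sT'\otimes\Dpf(Y)$. The functor
\[
\Psi\colon\sT\to\Dpf(Y),\qquad\mathcal{E}\mapsto(\mathrm{ev}\otimes\id)(\mathcal{E}\otimes q),
\]
satisfies $\Phi\Psi\cong\id_\sT$. We conclude by Proposition~\ref{p:retract}.
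\end{proof}

\begin{example}
Let $X$ be a proper normal variety. A noncommutative resolution of $X$ is a sheaf of algebras $\cA=\sheafEnd(\mathcal{F})$, with $\mathcal{F}$ reflexive, which locally has finite global dimension. Crepant resolutions in the sense of Van den Bergh \cite{vdb2004} are special cases. By Theorem~\ref{t:orders}, the derived category of any such resolution is geometric. The same holds for twisted resolutions, and for all other orders of finite global dimension. No condition on the ramification of the order or on the singularities of its center is needed.
\end{example}

\subsection{Stacks with proper good moduli spaces}

\begin{theorem}
\label{t:perfect}
Let $(X,\cA)$ be a coherent pair such that $\mathsf{R}\Gamma(X,\mathcal{F})$ is finite for every coherent sheaf $\mathcal{F}$. Let $\mathcal{E}\in\Db(X,\cA)$ be locally perfect over $\cA$, and assume that the dg algebra $\RHom(\mathcal{E},\mathcal{E})$ is smooth. Then the thick subcategory $\sC$ generated by $\mathcal{E}$ is geometric.
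\end{theorem}
\begin{proof}
For any $\cM\in\Db(X,\cA)$, the complex $\sheafHom_\cA(\mathcal{E},\cM)$ has bounded coherent cohomology. Hence $\RHom(\mathcal{E},\cM)$ is finite. In particular, $\sC$ is smooth and proper. By \ref{enum:adjoints}, the inclusion of $\sC$ into $\Db(X,\cA)$ has a right adjoint. So $\sC$ is a retract, and Theorem~\ref{t:main} applies.
\end{proof}

\begin{example}
\label{eg:good}
Let $X$ be an algebraic stack of finite type with affine diagonal and a proper good moduli space. The push-forward to the good moduli space has no higher direct images and preserves coherence \cite[Theorem~4.16]{alper2013}. Thus $X$ satisfies the hypothesis of Theorem~\ref{t:perfect}. This covers the stacks $[W^{\mathrm{ss}}/G]$, where a reductive group $G$ acts linearly on a projective scheme $W$. The scheme may be singular, and there may be strictly semistable points.
\end{example}

\subsection{Quasi-BPS categories}
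Let $S$ be a complex projective K3 surface. Let $v=dv_0$ be a Mukai vector, where $v_0$ is primitive and $\langle v_0,v_0\rangle\geq2$, and let $\sigma$ be a generic stability condition. For $d>1$, the moduli space of $\sigma$-semistable objects of class $v$ is a singular symplectic variety. Apart from O'Grady's example, it has no crepant resolution. P\u{a}durariu and Toda define the reduced quasi-BPS categories $\mathbb{T}^\sigma_S(v)^{\mathrm{red}}_w$, for $w\in\mathbb{Z}$, and propose those with $w$ coprime to $d$ as categorical replacements for such a resolution \cite{pt2023}.

\begin{theorem}
\label{t:bps}
If $w$ is coprime to $d$, then $\mathbb{T}^\sigma_S(v)^{\mathrm{red}}_w$ is geometric.
\end{theorem}
\begin{proof}
By \cite[Section~1.2]{pt2023}, this category is a component of a semi-orthogonal decomposition of $\Db(\mathfrak{M})$, where $\mathfrak{M}$ is the reduced moduli stack of $\sigma$-semistable objects of class $v$. This stack is of finite type. By \cite[Theorem~1.2(i)]{pt2023}, the category is smooth and proper when $w$ is coprime to $d$. Hence Theorem~\ref{t:main} applies.
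\end{proof}


\begin{thebibliography}{LMB00}

\bibitem[Alp13]{alper2013}
J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013), 2349--2402.

\bibitem[BLS16]{bls2016}
D.~Bergh, V.~A. Lunts and O.~M. Schn\"urer, \emph{Geometricity for derived categories of algebraic stacks}, Selecta Math. \textbf{22} (2016), 2535--2568.

\bibitem[BS20]{bs2020}
D.~Bergh and O.~M. Schn\"urer, \emph{Conservative descent for semi-orthogonal decompositions}, Adv. Math. \textbf{360} (2020).

\bibitem[Bla16]{blanc2016}
A.~Blanc, \emph{Topological K-theory of complex noncommutative spaces}, Compos. Math. \textbf{152} (2016), 489--555.

\bibitem[DD26]{dedeyn2026}
T.~De Deyn, \emph{A stacky resolution of singularities for orders by Azumaya algebras}, arXiv:2606.05137.

\bibitem[DG13]{dg2013}
V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013), 149--294.

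\bibitem[Efi20]{efimov2020}
A.~I. Efimov, \emph{Homotopy finiteness of some DG categories from algebraic geometry}, J. Eur. Math. Soc. \textbf{22} (2020), arXiv:1308.0135.

\bibitem[Efi23]{efimov2023}
A.~I. Efimov, \emph{Wall finiteness obstruction for DG categories}, preprint, 2023.

\bibitem[ELS20]{els2020}
A.~Elagin, V.~A. Lunts and O.~M. Schn\"urer, \emph{Smoothness of derived categories of algebras}, Mosc. Math. J. \textbf{20} (2020), 277--309.

\bibitem[Gai13]{gaitsgory2013}
D.~Gaitsgory, \emph{Ind-coherent sheaves}, Mosc. Math. J. \textbf{13} (2013), 399--528.

\bibitem[HLP20]{hlp2020}
D.~Halpern-Leistner and D.~Pomerleano, \emph{Equivariant Hodge theory and noncommutative geometry}, Geom. Topol. \textbf{24} (2020), 2361--2433.

\bibitem[Hir64]{hironaka1964}
H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

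\bibitem[Kap48]{kaplansky1948}
I.~Kaplansky, \emph{Rings with a polynomial identity}, Bull. Amer. Math. Soc. \textbf{54} (1948), 575--580.

\bibitem[KL15]{kl2015}
A.~Kuznetsov and V.~A. Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015), 4536--4625.

\bibitem[LMB00]{lmb2000}
G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[Orl16]{orlov2016}
D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. \textbf{302} (2016), 59--105.

\bibitem[PT23]{pt2023}
T.~P\u{a}durariu and Y.~Toda, \emph{Quasi-BPS categories for K3 surfaces}, arXiv:2309.08437.

\bibitem[Per22]{perry2022}
A.~Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi--Yau categories}, Compos. Math. \textbf{158} (2022), 287--333.

\bibitem[Qui73]{quillen1973}
D.~Quillen, \emph{Higher algebraic K-theory. I}, Lecture Notes in Math. \textbf{341}, Springer, 1973, 85--147.

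\bibitem[RS22]{rs2022}
T.~Raedschelders and G.~Stevenson, \emph{Proper connective differential graded algebras and their geometric realizations}, Eur. J. Math. \textbf{8} (2022).

\bibitem[SP]{stacks-project}
The Stacks Project Authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\bibitem[To\"e07]{toen2007}
B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. \textbf{167} (2007), 615--667.

\bibitem[TV07]{tv2007}
B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 387--444.

\bibitem[VdB04]{vdb2004}
M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, The legacy of Niels Henrik Abel, Springer, 2004, 749--770.

\end{thebibliography}

\end{document}
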